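\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\VMO}{\operatorname{VMO}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pr}{{\rm prod}}
\newcommand{\re}{{\rm rect}}
\newcommand{\ess}{{\rm ess}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\av}[1]{\langle #1\rangle}

\title{On the necessity of product BMO and VMO for bi-commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

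\begin{document}

\begin{abstract}
We determine which singular integrals characterize product $\BMO$ and product $\VMO$ through the boundedness and compactness of their bi-commutators $[T_1,[b,T_2]]$. Here $T_i$ runs over a finite non-degenerate system of paraproduct free Calder\'on--Zygmund operators, closed under adjoints and conjugation, and not necessarily of convolution type. The characterizations hold if and only if neither system has real joint approximate eigenfunctions, and at least one has no joint approximate eigenfunctions at all, outside Carleson families of cubes. Thus the Ferguson--Lacey lower bound, recently disproved for two Hilbert transforms, fails for all pairs of commutative systems, while it holds for the Hilbert transform paired with a system containing two anticommuting involutions. Sufficiency is reduced to a functional equation. Necessity is proved by constructing approximate inner functions adapted to a given system.
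\end{abstract}

\maketitle

\section{Introduction and main results}

Let $T$ be a Calder\'on--Zygmund operator (CZO) and $[b,T]f=bTf-T(bf)$. If the kernel of $T$ is non-degenerate, then $[b,T]$ is bounded on $L^p$ exactly when $b\in\BMO$, and compact exactly when $b\in\VMO$. This goes back to Coifman--Rochberg--Weiss \cite{CRW} and Uchiyama \cite{U78}; see Hyt\"onen \cite{H} for general kernels. The choice of $T$ plays no role.

Consider now the bi-commutator $[T_1,[b,T_2]]$ on $\R^d=\R^{d_1}\times\R^{d_2}$. Dalenc and Ou \cite{DO} proved that it is bounded for $b$ in the Chang--Fefferman space $\BMO_\pr$. Martikainen and Oikari \cite{MO} proved that it is compact for $b$ in $\VMO_\pr$, the closure of $C_c^\infty$. The necessary conditions known for general non-degenerate CZOs are the weaker rectangular ones \cite{AHLMO,MO}.

The necessity of $\BMO_\pr$ was asserted for Hilbert transforms in \cite{FL}, for Riesz transforms in \cite{LPPW} and for other multiplier families in \cite{DP}. An estimate used in \cite{FL} was refuted in \cite{HTV}. Very recently Limani--Perfekt--Rydhe \cite{LPR} and Ma--Lu--Zu \cite{MLZ} disproved the statement for Hilbert transforms, and Domelevo--Petermichl--Volberg \cite{DPV} disproved it for a dyadic shift. On the positive side, Blasco and Pott \cite{BP} characterized dyadic product $\BMO$ using the infinite family of all martingale transforms, and \cite{HTV} contains a dyadic lower bound under an extra assumption on the symbol.

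This leaves the question of which singular integrals do detect product $\BMO$. We answer it with a condition that is checked in one variable at a time.

\begin{defn}
A \emph{system} on $\R^m$ is a finite set $\cT$ of self-adjoint CZOs with $T1=0$, each of which is symmetric ($T^t=T$) or antisymmetric ($T^t=-T$). It is \emph{non-degenerate} if its span contains an operator whose kernel $K$ has the following property: for all $y$ and $r>0$ there is $x\notin B(y,r)$ with $|K(x,y)|,|K(y,x)|\gtrsim r^{-m}$.
\end{defn}

Examples are $\{iH\}$ and $\{iR_1,\dots,iR_m\}$, where $H$ and $R_j$ are the Hilbert and Riesz transforms. For any CZO with $T1=T^t1=0$, the operators $T,T^*,\bar T,T^t$ have the same span as a system.

A family of cubes is \emph{Carleson} if its members inside any cube $Q$ have total measure at most $C|Q|$.

\begin{defn}\label{def:spec}
Let $\lambda=(\lambda_T)\in\R^{\cT}$. A dyadic cube $Q$ is \emph{$(\varepsilon,L)$-good} for $\lambda$ if there is a function $v$ supported in $LQ$ with
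\[
\int v=0,\quad \|v\|_2=1,\quad |\nabla v|\le \frac{L}{\ell(Q)|Q|^{1/2}},\quad \max_{T\in\cT}\|Tv-\lambda_Tv\|_2\le\varepsilon .
\]
We write $\lambda\in\sigma(\cT)$ if for every $\varepsilon>0$ there is $L$ such that the $(\varepsilon,L)$-good cubes are not Carleson. We write $\lambda\in\sigma_\R(\cT)$ if this holds with real-valued $v$.
\end{defn}

Equivalently, $\sigma_\R(\cT)$ consists of those $\lambda\in\sigma(\cT)$ that vanish on the antisymmetric members of $\cT$. Indeed, $\int vTv=0$ for antisymmetric $T$. Conversely, for such $\lambda$ the real and imaginary parts of $v$ are again approximate eigenfunctions.

\begin{thm}\label{thm:main}
Let $\cT_i$ be a non-degenerate system on $\R^{d_i}$, $i=1,2$, and let $p_1,p_2\in(1,\infty)$. The following are equivalent.
\begin{enumerate}
\item For $b\in L^2_{\rm loc}(\R^d)$, all $[T_1,[b,T_2]]$ with $T_i\in\cT_i$ are bounded on $L^{p_1}L^{p_2}$ if and only if $b\in\BMO_\pr$.
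\item For $b\in L^2_{\rm loc}(\R^d)$, they are all compact on $L^{p_1}L^{p_2}$ if and only if $b\in\VMO_\pr$.
\item Both sets $\sigma_\R(\cT_i)$ are empty, and at least one of the sets $\sigma(\cT_i)$ is empty.
\end{enumerate}
That is, the characterizations hold according to the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$\cT_2\ \backslash\ \cT_1$ & $\sigma_\R\ne\emptyset$ & $\sigma_\R=\emptyset\ne\sigma$ & $\sigma=\emptyset$\\ \hline
$\sigma_\R\ne\emptyset$ & no & no & no\\ \hline
$\sigma_\R=\emptyset\ne\sigma$ & no & no & yes\\ \hline
$\sigma=\emptyset$ & no & yes & yes\\ \hline
\end{tabular}
\end{center}
If {\rm(3)} holds, the largest of the bi-commutator norms is comparable to $\|b\|_{\BMO_\pr}$. If {\rm(3)} fails, there is $b\notin\BMO_\pr$ whose bi-commutators are compact for all exponents.
\end{thm}

For smooth homogeneous multipliers with vector symbol $\mathbf m$, the set $\sigma$ is the range of $\mathbf m$. The condition $\sigma_\R=\emptyset$ then says that $\mathbf m(\xi)\ne\mathbf m(-\xi)$ for all $\xi\ne0$, which is the Janson--Uchiyama condition for characterizing $H^1$ \cite{U82}. Two Hilbert transforms belong to the central cell of the table.

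\begin{cor}\label{cor:main}
Let $\cT_1,\cT_2$ be non-degenerate systems.
\begin{enumerate}
\item[(a)] If each system is commutative, the characterizations fail. This covers all convolution systems, and all systems consisting of one operator.
\item[(b)] If $\cT_1$ consists of commuting symmetric operators, such as the real and imaginary parts of the Beurling transform, they fail for every $\cT_2$.
\item[(c)] If $\cT_1$ contains $S,S'$ with $S^2=S'^2=1$ and $SS'=-S'S$, and $\cT_2$ is the Hilbert or Riesz system, they hold.
\end{enumerate}
\end{cor}

For example, on the line let $S\psi_{I_\pm}=\psi_{I_\mp}$ and $S'\psi_{I_\pm}=\pm\psi_{I_\pm}$, where $\psi_I$ are smooth wavelets and $I_\pm$ are dyadic siblings. Then the three operators $[T,[b,H]]$ with $T\in\{H,S,S'\}$ characterize $\BMO_\pr(\R^2)$ and $\VMO_\pr(\R^2)$. We make no claim about operators with $T1\ne0$, or about families that are not closed under adjoints and conjugation.

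To prove that (3) is sufficient, we study symbols with product norm one and small bi-commutators. Their rectangular norm is small, and we show that this forces the mixed paraproducts to be small. On a typical rectangle, what is left of the bi-commutator converges to a functional equation on the algebras generated by the systems. Solving it produces characters, and these give points of $\sigma$ or $\sigma_\R$.

To prove that (3) is necessary, we assemble approximate eigenfunctions into a function $\theta$ that behaves like a conformal martingale stopped on the unit circle. Commutators with powers of $\theta$ then factor through Hankel matrices. This transfers the counterexample of \cite{MLZ}, which we use as a black box, to every pair of systems violating (3).

\subsection{Notation and definitions}
\begin{itemize}
\item The pairing $\av{f,g}=\int fg$ is bilinear, $a^t$ is the transpose, and $\bar af=\overline{a\bar f}$. Multiplication by $u$ is $M_u$. Unmarked operator norms are on $L^2$. Implicit constants may depend on the systems and the exponents.
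\item We fix real compactly supported $C^2$ orthonormal wavelets $\psi_I$ with scaling functions $\phi_I$. An index $I$ is a dyadic cube together with a wavelet type; $|I|$, $\ell(I)$ and inclusions refer to the cube. We write $f_I=\av{f,\psi_I}$, $e_I=|I|^{-1/2}\phi_I$ and $\av f_I=\av{f,e_I}$. Thus $\int e_I=1$, and $\av{\psi_K}_I=0$ unless $\ell(I)<\ell(K)$ and $I\subset CK$. The same notation is used for tensor products and rectangles $R=I\times J$.
\item $P_\cS$ is the projection onto the wavelets with indices in $\cS$, and $P_V$ is the projection onto those with $R\subset V$. The Carleson constant of $\cS$ is $[\cS]$.
\item $\rho(I,J)$ is the hyperbolic distance between $(c_I,\ell(I))$ and $(c_J,\ell(J))$, where $c_I$ is the centre. Balls of a given radius contain boundedly many indices, and bounded neighbourhoods of Carleson families are Carleson. An operator is \emph{banded} if its wavelet matrix is bounded and vanishes for large $\rho$.
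\item We use the norms
\[
\|u\|_{\BMO}^2=\sup_Q\frac1{|Q|}\sum_{I\subset Q}|u_I|^2,\qquad \|u\|_B=\sup_I\frac{|u_I|}{|I|^{1/2}},\qquad
\|b\|_\pr^2=\sup_\Omega\frac1{|\Omega|}\sum_{R\subset\Omega}|b_R|^2,
\]
where $\Omega$ is open and of finite measure. Restricting $\Omega$ to dyadic rectangles gives $\|b\|_\re$. Symbols are taken modulo functions of one variable. We denote by $\osc_q(b,I\times J)$ the normalized $L^q(I\times J)$ norm of $b-\fint_Ib-\fint_Jb+\fint_{I\times J}b$.
\item $\cN(b)=\max_{T_i\in\cT_i}\|[T_1,[b,T_2]]\|$.
\end{itemize}

\section{On paraproducts and the relevant function spaces}

\subsection{Known results}
Bi-commutators are bounded on every $L^{p_1}L^{p_2}$ by $C\|b\|_\pr$ \cite{DO,AHLMO}, and are compact there if $b\in\VMO_\pr$ \cite{MO}. For non-degenerate systems, \cite{AHLMO} gives
\begin{equation}\label{eq:rect}
\|b\|_\re\lesssim\sup_R\osc_2(b,R)\lesssim\cN(b).
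\end{equation}
If the bi-commutators are compact on $L^2$, then $\osc_2(b,R)\to0$ as a side length of $R$ tends to $0$ or $\infty$, or as $R$ moves to infinity \cite{MO}.

Let $\Pi_bf=\sum_Rb_R\av f_R\psi_R$. The Carleson embedding and John--Nirenberg inequalities \cite{CF}, together with square function and maximal estimates, give
\begin{equation}\label{eq:CF}
\begin{gathered}
\|\Pi_b\|\lesssim\|b\|_\pr,\qquad \|\Pi_bf\|_2\lesssim\|b\|_4\|f\|_4,\\
\|P_Vb\|_4\lesssim\|b\|_\pr|V|^{1/4},\qquad \osc_4(b,R)\lesssim\|b\|_\pr .
\end{gathered}
\end{equation}

The CZOs $a$ on $\R^m$ with $a1=a^t1=0$ form an algebra. They are the \emph{almost diagonal} operators: for some $\varepsilon>0$ and all $\ell(J)\le\ell(I)$,
\[
|a_{IJ}|+|a_{JI}|\lesssim\Big(\frac{\ell(J)}{\ell(I)}\Big)^{m/2+\varepsilon}\Big(1+\frac{|c_I-c_J|}{\ell(I)}\Big)^{-m-\varepsilon}.
\]
Any matrix with this bound is bounded on $L^p$, $1<p<\infty$, and on $\BMO$; see \cite[Chapter 8]{MC} and \cite{FJ}. Hence the part $a^{(L)}$ of $a$ where $L\le\rho<L+1$ has norm $O(e^{-cL})$ on these spaces. In particular, $a$ is a limit of banded operators in all these norms.

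We also use three elementary estimates. If $\zeta$ has mean zero, is supported in $CJ$ and satisfies $|\zeta|+\ell(J)|\nabla\zeta|\le|J|^{-1}$, then $|\av{u,\zeta}|\lesssim\|u\|_B$. Further, for cubes $Q$ of any dyadic grid,
\begin{equation}\label{eq:elem}
\sup_{\rho(I,Q)\le L}\Big|\av u_I-\fint_Qu\Big|\lesssim_L\|u\|_B,\qquad
\sum_{\rho(I,Q)\le L}|Q|\Big|\av f_I-\fint_Qf\Big|^2\lesssim_L\|f\|_2^2 .
\end{equation}
These follow by expanding $\zeta$ and $e_I-1_Q/|Q|$ in wavelets, since the contribution of a scale decays geometrically with its distance from the scale of $J$ or $Q$.

\subsection{Terms controlled by the rectangular norm}
We consider maps $X(u)=\sum_Iu_IX_I$, where the $X_I$ are operators on $L^2(\R^m)$. We call $X$ \emph{bounded} if $\|X(u)\|\lesssim\|u\|_{\BMO}$. We call it \emph{tame} if, for all finite families of Hilbert space operators $B_I$,
\[
\Big\|\sum_IX_I\otimes B_I\Big\|\lesssim\|B\|_*:=\sup_Q\frac1{|Q|^{1/2}}\Big\|\sum_{I\subset Q}(B_I^*B_I+B_IB_I^*)\Big\|^{1/2}.
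\]
Tameness is preserved by transposition, by multiplication with fixed bounded operators and by restricting the set of indices. Our basic maps are
\[
C_a(u)=[a,M_u],\qquad \pi_uf=\sum_Iu_I\av f_I\psi_I,\qquad \Lambda_u=\pi_u+\pi_u^t,\qquad D_uf=\sum_I\av u_If_I\psi_I .
\]

Put $(X\otimes Y)(b)=\sum b_{I\times J}X_I\otimes Y_J$. If $X$ is bounded, the numbers $\av{X_If,g}$ are the wavelet coefficients of an $H^1$ function. So for bounded $X,Y$ and $\|b\|_\re<\infty$, the atomic decomposition shows that the series converges absolutely when tested on elementary tensors. Estimates for finite wavelet sums therefore extend to such $b$. Applying $H^1$--$\BMO$ duality in one variable at a time, we also have $[T_1,[b,T_2]]=-(C_{T_1}\otimes C_{T_2})(b)$ whenever $\sup_R\osc_2(b,R)<\infty$.

\begin{lem}\label{lem:tensor}
If one of $X,Y$ is tame and the other is bounded, then $\|(X\otimes Y)(b)\|\lesssim\|b\|_\re$.
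\end{lem}

\begin{proof}
Let $X$ be tame. In terms of wavelet coefficients, $\BMO$ is a Banach lattice. By Krivine's theorem \cite[Theorem 1.f.14]{LT}, bounded operators between Banach lattices have bounded $\ell^2$-valued extensions. Applied to $u\mapsto Y(u)f$, this gives
\begin{equation}\label{eq:krivine}
\Big\|\sum_jY(u_j)^*Y(u_j)\Big\|\lesssim\|(u_j)_j\|_{\BMO(\ell^2)}^2 .
\end{equation}
By transposition the same holds for $\sum_jY(u_j)Y(u_j)^*$. Hence $B_I=Y(\sum_Jb_{I\times J}\psi_J)$ satisfies $\|B\|_*\lesssim\|b\|_\re$.
\end{proof}

\begin{lem}\label{lem:tame}
The maps
\[
M_u-D_u-\Lambda_u,\qquad [a,D_u]\ \ (a\text{ almost diagonal}),\qquad a\pi_u-\pi_{au}\ \ (a\text{ banded})
\]
are tame, and these operators have norm $\lesssim\|u\|_B$. In particular, $C_a(u)-[a,\Lambda_u]$ is tame. If $\cS$ is Carleson, then $P_\cS\pi_u$ and $\pi_uP_\cS$ are tame with constant $\lesssim[\cS]^{1/2}$.
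\end{lem}

\begin{proof}
The first operator is symmetric, and for $\ell(J)\le\ell(I)$ its matrix entry is
\[
\int(u-\av u_J)(\psi_I-\av{\psi_I}_J)\psi_J .
\]
This vanishes unless $J\subset CI$, and is $O(\|u\|_B(\ell(J)/\ell(I))^{m/2+1})$. The second operator has entries $a_{IJ}(\av u_J-\av u_I)$, which are $O(\|u\|_B|a_{IJ}|(1+\rho(I,J)))$ by \eqref{eq:elem}. The third maps $f$ to the function with coefficients $\sum_Ja_{IJ}u_J(\av f_J-\av f_I)$, and the second estimate in \eqref{eq:elem} applies. These arguments remain valid for operator coefficients, and $\sup_I|I|^{-1/2}\|B_I\|\le\|B\|_*$.

The last inequality and the Carleson embedding theorem handle $P_\cS\pi_u$. For $\pi_uP_\cS$, let $f=\sum_{K\in\cS}f_K\psi_K$ be Hilbert space valued. Expanding the square and using Cauchy--Schwarz in $I$, we get
\begin{align*}
\sum_I\|B_I\av f_I\|^2&\lesssim\|B\|_*^2\sum_{CK\cap CK'\ne\emptyset}\frac{\min(|K|,|K'|)}{|K|^{1/2}|K'|^{1/2}}\|f_K\|\|f_{K'}\|\\
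&\lesssim\|B\|_*^2\Big\|\sum_{K\in\cS}\|f_K\|\frac{1_{3CK}}{|K|^{1/2}}\Big\|_2^2 .
\end{align*}
The dual Carleson embedding bounds this by $C[\cS]\|B\|_*^2\|f\|_2^2$.
\end{proof}

The next lemma replaces mollification, which is not available for non-convolution operators. Let $P_N$ be the projection onto the wavelets with $I\subset Q_N:=[-2^N,2^N)^m$ and $\ell(I)\ge2^{-N}$. On $\R^d$ it denotes the tensor product of two such projections.

\begin{lem}\label{lem:trunc}
Let $\mathbf C=C_{T_1}\otimes C_{T_2}$ with $T_i\in\cT_i$. Then, uniformly in $N$,
\[
\|\mathbf C(P_Nb)-P_N\mathbf C(b)P_N\|\lesssim\|b\|_\re .
\]
\end{lem}

\begin{proof}
Write $P=P_N$. By Lemma \ref{lem:tensor} it is enough to show, in one parameter, that $C_T(Pu)-PC_T(u)P$ is uniformly tame. Let $\cS_L$ consist of the $I$ with
\[
\operatorname{dist}(I,\partial Q_N)\le Ce^L\ell(I)\qquad\text{or}\qquad|\log(2^N\ell(I))|\le L+C.
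\]
Then $[\cS_L]\lesssim1+L$. We have $\pi_{Pu}-P\pi_uP=P\pi_uP_{\cS_0}(1-P)$. So by Lemma \ref{lem:tame}, $C_T(Pu)$ agrees up to tame maps with
\[
[T,P\Lambda_uP]=P[T,\Lambda_u]P+[T,P]\Lambda_uP+P\Lambda_u[T,P].
\]
The first term differs from $PC_T(u)P$ by a tame map. The other two are tame, since $[T,P]=\sum_LP_{\cS_L}[T^{(L)},P]P_{\cS_L}$ and $\|T^{(L)}\|\lesssim e^{-cL}$.
\end{proof}

\subsection{Symbols with small rectangular norm}
Unlike $\Pi_b$, the mixed paraproducts gain a power of the rectangular norm. The proof adds a fourth moment estimate to the level set decomposition used, for instance, in \cite{MPTT}.

\begin{lem}\label{lem:mixed}
We have $\|(\pi^t\otimes\pi)(b)\|=\|(\pi\otimes\pi^t)(b)\|\lesssim\|b\|_\re^{1/4}\|b\|_\pr^{3/4}$.
\end{lem}

\begin{proof}
The two operators are transposes of each other. Let $\|b\|_\pr=1$, $r=\|b\|_\re$ and $\beta_R=|b_R||R|^{-1/2}$. With $\mathcal M$ the Hardy--Littlewood maximal function, put
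\[
F_I(x)=\frac{1_I(x_1)}{|I|^{1/2}}\mathcal M(\av{f,\psi_I})(x_2),\qquad G_J(x)=\frac{1_J(x_2)}{|J|^{1/2}}\mathcal M(\av{g,\psi_J})(x_1).
\]
Their $\ell^2$ sums $F,G$ satisfy $\|FG\|_1\lesssim\|f\|_2\|g\|_2$. We must bound $\sum_Rt_R$, where for all $x\in R=I\times J$,
\[
t_R:=|b_R\av{f,\psi_I\otimes e_J}\av{g,e_I\otimes\psi_J}|\lesssim|R|\beta_RF_I(x)G_J(x).
\]

Let $\Omega_k=\{FG>2^k\}$, and let $\mathcal R_k$ consist of the $R$ with $|R\cap\Omega_k|>|R|/4\ge|R\cap\Omega_{k+1}|$. Every $R$ with $t_R\ne0$ belongs to some $\mathcal R_k$. The union $\tilde\Omega_k$ of $\mathcal R_k$ has measure $\lesssim|\Omega_k|$. The function $\tau_R=\sum_{R'\subset R}\beta_{R'}^21_{R'}$ has average at most $r^2$ on $R$. So for $R\in\mathcal R_k$, the set $E_R=\{x\in R\setminus\Omega_{k+1}:\tau_R(x)\le4r^2\}$ has measure at least $|R|/2$. Consequently
\[
\sum_{R\in\mathcal R_k}t_R\lesssim2^k\int_{\tilde\Omega_k}\|A(x)\|\,dx,
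\]
where the matrix $A(x)$ has entries $A_{IJ}=\beta_R1_{E_R}(x)$ for $R\in\mathcal R_k$, and zero otherwise.

Let $s(x)$ be the Hilbert--Schmidt norm of $A(x)$, so that $\int s^2\le|\tilde\Omega_k|$. The cubes containing a point are nested. By symmetry, Cauchy--Schwarz and the bound on $\tau_R$,
\[
\|A\|^4\le\operatorname{tr}\big((AA^t)^2\big)\le4\sum_{I'\subset I,\ J'\subset J}(A_{IJ}A_{I'J'})(A_{IJ'}A_{I'J})\le4\cdot2rs\cdot s^2 .
\]
H\"older's inequality gives $\sum_{\mathcal R_k}t_R\lesssim r^{1/4}2^k|\Omega_k|$, and we sum over $k$.
\end{proof}

We also need a form of Journ\'e's covering lemma \cite{J}; compare \cite{FL,CLMP}.

\begin{lem}\label{lem:journe}
For every finite union $\Omega$ of dyadic rectangles there is $V\supset\Omega$ with $|V|\lesssim|\Omega|$ such that, for all $k\ge1$,
\[
\sum_{R\subset\Omega,\ 2^kR\not\subset V}|b_R|^2\lesssim k\|b\|_\re^2|\Omega| .
\]
\end{lem}

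\begin{proof}
Let $\Omega_1$ be the union of the dyadic rectangles in which $\Omega$ has density at least $1/2$, and obtain $\Omega_2$ from $\Omega_1$ in the same way. Let $V$ be the union of $3R$ over dyadic $R\subset\Omega_2$. With $I^{(k)}$ the $k$th dyadic ancestor, $I^{(k)}\times J^{(k)}\subset\Omega_2$ implies $2^k(I\times J)\subset V$.

Put $E_I=\bigcup\{J:I\times J\subset\Omega\}$. If $I\times J\subset\Omega$ but $I^{(k)}\times J\not\subset\Omega_1$, then more than half of $J$ lies in $E_I\setminus E_{I^{(k)}}$. These rectangles therefore contribute at most
\[
2\|b\|_\re^2\sum_I|I||E_I\setminus E_{I^{(k)}}|\le2k\|b\|_\re^2|\Omega|,
\]
because each point lies in at most $k$ of the sets $I\times(E_I\setminus E_{I^{(k)}})$.

Next put $G_J=\bigcup\{I:I\times J\subset\Omega_1\}$. If $I^{(k)}\times J\subset\Omega_1$ but $I^{(k)}\times J^{(k)}\not\subset\Omega_2$, then more than half of $I^{(k)}$ lies in $G_J\setminus G_{J^{(k)}}$. In the same way these rectangles contribute at most $2k\|b\|_\re^2|\Omega_1|$.
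\end{proof}

\section{The spectrum of a system}

In Definition \ref{def:spec} we may equivalently ask that $v$ be a unit vector in the span of the $\psi_I$ with $\rho(I,Q)\le L$. Such vectors have the required support and smoothness with a larger $L$. Conversely, the functions in the definition are uniformly approximated in $L^2$ by such vectors. We use this form from now on.

Let $\mathfrak A$ be the norm closure of the banded operators. Let $\mathfrak J$ be the closure of the banded operators $a$ with $a=P_\cS aP_\cS$ for some Carleson $\cS$. It is an ideal of the $C^*$-algebra $\mathfrak A$. It is proper, since no Carleson family contains all indices. Put $\|a\|_\ess=\operatorname{dist}(a,\mathfrak J)$. The unital algebra $\cA$ generated by a system $\cT$ consists of almost diagonal operators, so $\cA\subset\mathfrak A$.

\begin{lem}\label{lem:char}
If $\chi$ is a character of $\cA$ with $|\chi(a)|\le\|a\|_\ess$ for all $a$, then $(\chi(T))_{T\in\cT}\in\sigma(\cT)$.
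\end{lem}

\begin{proof}
The character extends to the $C^*$-subalgebra of $\mathfrak A/\mathfrak J$ generated by $\cA$. Thus $\lambda_T=\chi(T)$ is real, and $h=\sum_T(T-\lambda_T)^2$ is not invertible in $\mathfrak A/\mathfrak J$. Suppose that for some $\varepsilon$ the $(\varepsilon,L)$-good cubes are Carleson for all $L$. We show that $h$ is then invertible.

We use a slowly varying partition of unity, of the kind known as property A in coarse geometry. Given an integer $K$ and a dyadic cube $Q$, let
\[
w_Q(I)^2=\frac{|Q\cap(c_I+[0,\ell(Q))^m)|}{K|Q|}\qquad\text{if }\ell(I)<\ell(Q)\le2^K\ell(I),
\]
and $w_Q(I)=0$ otherwise. Then $\sum_Qw_Q(I)^2=1$, and $w_Q$ is supported where $\rho(I,Q)\le L(K)$. If $\rho(I,J)\le L_0$, then
\[
\sum_Q|w_Q(I)-w_Q(J)|^2\le\sum_Q|w_Q(I)^2-w_Q(J)^2|\lesssim_{L_0}K^{-1}.
\]
Regard $w_Q$ as a wavelet multiplier. The sum $\sum_Q\|[a,w_Q]u\|_2^2$ is $O(K^{-1})\|u\|_2^2$ for banded $a$, and at most $4\|a\|^2\|u\|_2^2$ for any $a$. So for large $K$,
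\[
\sum_T\sum_Q\|[T,w_Q]u\|_2^2\le\tfrac14\varepsilon^2\|u\|_2^2 .
\]
Let $L=L(K)$, and let $\cS$ be the $L$-neighbourhood of the $(\varepsilon,L)$-good cubes; it is Carleson. If $Q$ is not good, then $\varepsilon^2\|w_Qu\|_2^2\le\sum_T\|(T-\lambda_T)w_Qu\|_2^2$. Summing over $Q$ gives
\[
\varepsilon^2\|u\|_2^2\le2\sum_T\|(T-\lambda_T)u\|_2^2+\tfrac12\varepsilon^2\|u\|_2^2+\varepsilon^2\|P_\cS u\|_2^2 .
\]
Since $P_\cS\in\mathfrak J$, we get $h\ge\varepsilon^2/4$ in the quotient.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}, given Theorem \ref{thm:main}]
A commutative system generates a non-zero commutative $C^*$-subalgebra of $\mathfrak A/\mathfrak J$. This has a character, so $\sigma\ne\emptyset$. If all members are symmetric, then $\sigma=\sigma_\R$. This proves (a) and (b). A point of $\sigma(\cT)$ satisfies every polynomial relation satisfied by $\cT$. The relations in (c) have no scalar solution, and $\sum_j(iR_j)^2=1$ excludes $\lambda=0$ for the Riesz system.
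\end{proof}

\section{Sufficiency of the spectral condition}

\subsection{A functional equation}

\begin{lem}\label{lem:alg}
Let $\cA_1,\cA_2$ be unital complex algebras. Let $\alpha,\gamma$ be bilinear forms on $\cA_1\times\cA_2$ with $\alpha(1,1)=\gamma(1,1)=1$ and
\begin{equation}\label{eq:func}
\alpha(ac,a'c')-\alpha(ac,a')\gamma(1,c')-\alpha(a,a'c')\gamma(c,1)+\alpha(a,a')\gamma(c,c')=0
\end{equation}
for all $a,c\in\cA_1$ and $a',c'\in\cA_2$. Then one of the following holds.
\begin{enumerate}
\item[(i)] One of $\gamma_1=\gamma(\cdot,1)$ and $\gamma_2=\gamma(1,\cdot)$ is a character.
\item[(ii)] There are $r_i\in\cA_i$ such that both $a\mapsto\alpha(ar_1,1)$ and $a'\mapsto\alpha(1,a'r_2)$ are characters.
\end{enumerate}
\end{lem}

\begin{proof}
The formulas $(c\xi)(a,a')=\xi(ac,a')$ and $(c'\xi)(a,a')=\xi(a,a'c')$ define commuting left actions of $\cA_1$ and $\cA_2$ on bilinear forms. By \eqref{eq:func},
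\[
(c-\gamma_1(c))(c'-\gamma_2(c'))\alpha\in\C\alpha .
\]
Suppose (i) fails. There is $c'\in\ker\gamma_2$ with $\beta:=c'\alpha\ne0$. Otherwise $\cA_2$ would act on $\alpha$ by the scalars $\gamma_2$, making $\gamma_2$ a character. The forms $(c-\gamma_1(c))\beta$ lie in $\C\alpha$, and for the same reason they are not all zero. Hence $W:=\operatorname{span}\{\alpha,\beta\}$ equals $\cA_1\beta$ and contains $\cA_1\alpha$.

We claim that $\cA_1$ acts commutatively on $\cA_1\alpha$. This is clear if the dimension is one. Otherwise $\cA_1\alpha=W$ has dimension two, and $c'W=\cA_1\beta=W$. Then $c'$ acts on $W$ as a non-scalar $2\times2$ matrix, and the commutant of such a matrix is commutative.

Restricting to $a'=1$, we see that the functionals $a\mapsto\alpha(ar,1)$, $r\in\cA_1$, form a non-zero finite-dimensional space with a commutative action. A common eigenvector $\xi$ satisfies $\xi(c)=\chi(c)\xi(1)$ for a character $\chi$. Normalizing $\xi$ gives $r_1$. The second variable is symmetric.
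\end{proof}

\subsection{The a priori estimate}

\begin{prop}\label{prop:apriori}
Under condition {\rm(3)} of Theorem \ref{thm:main}, we have $\|b\|_\pr\lesssim\cN(b)$ for all finite wavelet sums $b$.
\end{prop}

\begin{proof}
Suppose that $\|b_n\|_\pr=1$ and $\cN(b_n)\to0$. By \eqref{eq:rect}, $\|b_n\|_\re\to0$. Choose $k_n\to\infty$ with $k_n\|b_n\|_\re^2\to0$. Lemma \ref{lem:journe}, applied to a nearly extremal set, gives sets $V_n$ and families $\cU_n$ with
\begin{equation}\label{eq:UV}
\sum_{R\in\cU_n}|(b_n)_R|^2\gtrsim|V_n|,\qquad 2^{k_n}R\subset V_n\ \text{ and }\ (b_n)_R\ne0\ \text{ for }R\in\cU_n .
\end{equation}
We drop the index $n$ and put $f=1_V$. Let $\mathbb E$ be the average over $R\in\cU$ with weights proportional to $|b_R|^2$. Let $\cA_i$ be the unital algebra generated by $\cT_i$. For $R\in\cU$ and bounded operators $a,a'$, define
\[
\alpha_R(a,a')=\frac{((a\otimes a')P_Vb)_R}{b_R},\qquad \gamma_R(a,a')=\av{(a\otimes a')f}_R .
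\]
For large $n$ we have $\alpha_R(1,1)=\gamma_R(1,1)=1$. Since $f$ is real, $\gamma_R(\bar a,\bar a')=\overline{\gamma_R(a,a')}$.

\emph{Step 1: the equation.} Fix $a,c\in\cA_1$ and $a',c'\in\cA_2$. Let $\Phi_R$ be the left side of \eqref{eq:func} for the forms $\alpha_R,\gamma_R$. We claim that
\begin{equation}\label{eq:step1}
\mathbb E|\Phi_R|^2\to0 .
\end{equation}
The Leibniz rule gives $\|(C_c\otimes C_{c'})(b)\|\lesssim\cN(b)\to0$. By Lemmas \ref{lem:tensor} and \ref{lem:tame} we may replace $C_c,C_{c'}$ with $[c,\Lambda],[c',\Lambda]$. By Lemma \ref{lem:mixed} we may then discard the mixed terms. Thus
\begin{equation}\label{eq:two}
\big\|([c,\pi]\otimes[c',\pi])(b)+([c,\pi^t]\otimes[c',\pi^t])(b)\big\|\to0 .
\end{equation}

Let $A,A'$ be tensor products of almost diagonal operators. We show that
\begin{equation}\label{eq:loc}
\|P_\cU A\Pi_b^tA'f\|_2+\|P_\cU(A\Pi_b-\Pi_{AP_Vb})A'f\|_2=o(|V|^{1/2}).
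\end{equation}
By \eqref{eq:CF} and approximation in the $L^2$ and $L^4$ operator norms, we may assume that the factors of $A,A'$ are banded.

We have $\Pi_b^tA'f=\sum_{R'}b_{R'}(A'f)_{R'}e_{R'}$. After applying $A$, the term $R'$ contributes to the coefficient at $R\in\cU$ only if $R'\subset CR$. In that case $(A'f)_{R'}$ involves only wavelets supported in $C'R$. For large $n$ we have $f=1$ there, by \eqref{eq:UV}. So the first term of \eqref{eq:loc} vanishes.

Similarly $P_\cU A\Pi_b=P_\cU A\Pi_{P_Vb}$ for large $n$. Lemmas \ref{lem:tensor} and \ref{lem:tame}, applied in one variable at a time, give $\|A\Pi_{P_Vb}-\Pi_{AP_Vb}\|\lesssim\|b\|_\re$. This proves \eqref{eq:loc}.

Now apply the operator in \eqref{eq:two} to $f$, and then apply $P_\cU(a\otimes a')$. Expand the commutators and use \eqref{eq:loc} on each term. Up to an error $o(|V|^{1/2})$ in $L^2$, the result is $\sum_{R\in\cU}b_R\Phi_R\psi_R$. Hence \eqref{eq:step1} follows from \eqref{eq:UV}.

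\emph{Step 2: moments.} By \eqref{eq:CF} and \eqref{eq:UV},
\begin{equation}\label{eq:mom}
\mathbb E|\alpha_R(a,a')|^2+\mathbb E|\gamma_R(a,a')|^2\lesssim\|a\|^2\|a'\|^2 .
\end{equation}
Let $\cS$ be Carleson. Lemmas \ref{lem:tensor} and \ref{lem:tame} give $\|\Pi_b(P_\cS\otimes1)\|\to0$. Also, with $E_I=\bigcup\{J:I\times J\subset V\}$,
\[
\|(P_\cS\otimes1)P_Vb\|_2^2\le\|b\|_\re^2\sum_{I\in\cS}|I||E_I|\le[\cS]\|b\|_\re^2|V|=o(|V|).
\]
So the left side of \eqref{eq:mom} tends to zero when $a=P_\cS aP_\cS$ and $a'=1$. It follows that
\begin{equation}\label{eq:ess}
\limsup_n\big(\mathbb E|\alpha_R(a,1)|^2+\mathbb E|\gamma_R(a,1)|^2\big)\lesssim\|a\|_\ess^2,\qquad a\in\cA_1,
\end{equation}
and likewise in the second variable.

\emph{Step 3: choice of a rectangle.} Suppose that countably many non-negative functions $W_j=W_{j,n}$ on $\cU_n$ satisfy $\limsup_n\mathbb EW_j\le m_j$, and that $\sum_jC_j^{-1}<1$. Markov's inequality and a diagonal argument give $R_n\in\cU_n$ with $\limsup_nW_j(R_n)\le C_jm_j$ for every $j$.

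We apply this to the quantities in \eqref{eq:step1} and \eqref{eq:mom} for all words in the generators. We also include those in \eqref{eq:ess}, in both variables, for all $a=q^kw$, where $w$ is a word and $q$ is a polynomial in the generators with coefficients in $\mathbb Q+i\mathbb Q$. For these we can take $C_j=C_{q,w}k^2$. Along a subsequence, $\alpha_{R_n}$ and $\gamma_{R_n}$ converge pointwise on $\cA_1\times\cA_2$ to forms $\alpha,\gamma$ as in Lemma \ref{lem:alg}. Moreover,
\[
|\alpha(q^kw,1)|+|\gamma(q^kw,1)|\le C'_{q,w}\,k\,\|q\|_\ess^k,\qquad k\ge1,
\]
and likewise in the second variable.

Taking $k$th roots, each character $\chi$ provided by Lemma \ref{lem:alg} satisfies $|\chi(q)|\le\|q\|_\ess$. By continuity in the coefficients this holds for all polynomials, so Lemma \ref{lem:char} applies. In case (ii), both sets $\sigma(\cT_i)$ are non-empty. In case (i), the character $\chi=\gamma_i$ satisfies $\chi(\bar T)=\overline{\chi(T)}=\chi(T)$ for $T\in\cT_i$. Since $\bar T=T^t$, it vanishes on the antisymmetric members, and $\sigma_\R(\cT_i)\ne\emptyset$. Either case contradicts (3).
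\end{proof}

\subsection{General symbols and compactness}

\begin{proof}[Proof that {\rm(3)} implies {\rm(1)} and {\rm(2)}]
Only the lower bounds remain. Each bi-commutator equals its transpose up to sign. So if it is bounded or compact on $L^{p_1}L^{p_2}$, it is so on the dual space, and by interpolation on $L^2$. (For compactness, approximate it by finite rank operators simultaneously on both spaces, using averages over finitely many cubes.) We may thus assume $p_1=p_2=2$.

If $\cN(b)<\infty$, then Proposition \ref{prop:apriori}, Lemma \ref{lem:trunc} and \eqref{eq:rect} give
\[
\|P_Nb\|_\pr\lesssim\cN(P_Nb)\lesssim\cN(b).
\]
Letting $N\to\infty$ proves (1), with comparable norms.

Suppose the bi-commutators are compact. Then $\|b-P_Nb\|_\re\to0$. Indeed, by the vanishing of $\osc_2$, only finitely many dyadic $R_0$ have $\sum_{R\subset R_0}|b_R|^2>\varepsilon|R_0|$, and for these we use dominated convergence. The error in Lemma \ref{lem:trunc} tends to zero for each finite wavelet sum, since its bi-commutators are compact. By the uniform bound, it tends to zero for $b$. As $P_N\mathbf C(b)P_N\to\mathbf C(b)$ in norm, we get $\cN(b-P_Nb)\to0$. By (1), $\|b-P_Nb\|_\pr\to0$, and $P_Nb\in C_c\subset\VMO_\pr$.
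\end{proof}

\section{Necessity of the spectral condition}

Ma, Lu and Zu \cite[Theorem 1.1]{MLZ} constructed a bounded Hankel form on $H^2(\mathbb T^2)$ whose analytic symbol is not in $L^4$; see also \cite{LPR}. Fej\'er means do not increase the norm of the form. Multiplying them by $zw$ gives the following statement.

\begin{thm}[\cite{MLZ}]\label{thm:MLZ}
There are polynomials $p(z,w)=\sum_{k,k'\ge1}\beta_{kk'}z^kw^{k'}$ with $\|p\|_{L^4(\mathbb T^2)}$ arbitrarily large, for which the matrix $\Gamma=(\beta_{j+l+1,\,j'+l'+1})_{(j,j'),(l,l')}$ has norm at most one on $\ell^2(\mathbb N_0^2)$.
\end{thm}

\subsection{Approximate inner functions}

\begin{prop}\label{prop:inner}
Let $\lambda\in\sigma(\cT)$. There are finite wavelet sums $\theta_n$, supported in cubes $Q_n$, such that
\begin{enumerate}
\item[(a)] $|\theta_n|\le1$, $\fint_{Q_n}|\theta_n|^2\to1$ and $\|\theta_n\|_B\to0$;
\item[(b)] $\|T\pi_{\theta_n}-\lambda_T\pi_{\theta_n}\|\to0$ for all $T\in\cT$;
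\item[(c)] $\|\pi_{\theta_n}^t\,q(D_{\theta_n},D_{\theta_n}^*)\,\pi_{\theta_n}\|\to0$ for every polynomial $q$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\varepsilon>0$. For each $T\in\cT$ choose a banded $T'$, vanishing for $\rho>L_0$, such that $T-T'$ has norm at most $\varepsilon$ on $L^2$ and on $\BMO$. Choose $L$ so that the $(\varepsilon,L)$-good cubes are not Carleson.

Every cube lies in a cube of comparable size from one of $3^m$ shifted dyadic grids. Also, finite unions of Carleson families are Carleson. After enlarging $L$, we therefore find a non-Carleson family $\mathcal G$ in one grid, whose cubes have mutual $\rho$-distance greater than $2(L+L_0)$, with the following property. For $Q\in\mathcal G$ there is $v_Q$ in the span of the $\psi_I$ with $\rho(I,Q)\le L$, supported in $Q$, with
\[
\|v_Q\|_2^2=|Q|,\qquad \|(T-\lambda_T)v_Q\|_2\le\varepsilon|Q|^{1/2}.
\]
If $\lambda\in\sigma_\R$ we take $v_Q$ real. Below, $K$ denotes constants that depend on these choices. We then choose $\eta>0$ small and $N$ large. The sequence is obtained by letting $\varepsilon\to0$, $K\eta\to0$ and $\eta^2N\to\infty$.

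\emph{Construction and proof of} (a). There are $Q_0\in\mathcal G$ and a finite family $\mathcal G_0\subset\mathcal G$ of subcubes of $Q_0$, including $Q_0$, that covers a set of measure $(1-\varepsilon)|Q_0|$ at least $N$ times. Otherwise the measures of the generations of $\mathcal G$ below any cube would decay geometrically, and $\mathcal G$ would be Carleson.

Let $\nu(Q)$ be the number of strict ancestors of $Q$ in $\mathcal G_0$, and let $\theta_Q=\eta\sum i^{\nu(Q')}v_{Q'}$, summed over these ancestors. Let $\delta=K\eta$ bound $\eta(|v_Q|+\ell(Q)|\nabla v_Q|)$. Then $\theta_Q$ has oscillation $O(\delta)$ on $Q$. Going from large cubes to small, accept $Q\in\mathcal G_0$ if its ancestors were accepted and $|\theta_Q|\le1-\delta$ on $Q$. Let $\cS$ be the family of accepted cubes, and put
\[
\theta=\eta\sum_{Q\in\cS}i^{\nu(Q)}v_Q .
\]
Then $|\theta|\le1$. The summands involve disjoint sets of wavelets, so $\|\theta\|_B\le K\eta$, and
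\begin{equation}\label{eq:pack}
\eta^2\sum_{Q'\in\cS,\ Q'\subset Q}|Q'|=\int_Q|\theta-\theta_Q|^2\le4|Q|,\qquad Q\in\cS .
\end{equation}
On a maximal rejected cube, $|\theta|\ge1-O(\delta)$. By \eqref{eq:pack}, the points of $Q_0$ lying in no rejected cube have measure at most $(\varepsilon+4\eta^{-2}N^{-1})|Q_0|$. This proves (a).

\emph{Proof of} (b). The functions $(T'-\lambda_T)v_Q$ involve disjoint sets of wavelets and have norm at most $2\varepsilon|Q|^{1/2}$. Consider the sum of the squared coefficients of $(T'-\lambda_T)\theta$ over $I\subset J$, for a dyadic cube $J$. By \eqref{eq:pack}, the cubes $Q\subset3J$ contribute $O(\varepsilon^2|J|)$. The other cubes reach only indices with $\ell(I)\ge\ell(J)/K$, and contribute at most $K\eta^2|J|$. Hence $\|(T-\lambda_T)\theta\|_{\BMO}\lesssim\varepsilon+K\eta$. Lemma \ref{lem:tame}, applied to $T'$, gives $\|T\pi_\theta-\pi_{T\theta}\|\lesssim\varepsilon+K\eta$, and (b) follows.

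\emph{Proof of} (c). Write $Z=q(D_\theta,D_\theta^*)$. If $\lambda\notin\sigma_\R$, take an antisymmetric $T$ with $\lambda_T\ne0$. By Lemma \ref{lem:tame}, $\|[T,Z]\|\to0$. By (b) and its transpose, up to errors tending to zero,
\[
\lambda_T\pi_\theta^tZ\pi_\theta=\pi_\theta^tZT\pi_\theta=\pi_\theta^tTZ\pi_\theta=-\lambda_T\pi_\theta^tZ\pi_\theta .
\]

Now let $\lambda\in\sigma_\R$ and $\|f\|_2=\|g\|_2=1$. Then
\[
\av{\pi_\theta^tZ\pi_\theta f,g}=\sum_I\av{\theta,\psi_I}^2\,q\big(\av\theta_I,\overline{\av\theta_I}\big)\av f_I\av g_I .
\]
For the indices $I$ belonging to $v_Q$, replace each average $\av\cdot_I$ by $\fint_Q$. By \eqref{eq:elem}, \eqref{eq:pack} and the Carleson embedding, the error is $O_q(K\eta)$. Since $v_Q$ is real, the numbers $\av{\theta,\psi_I}^2$ for these $I$ add up to $\eta^2(-1)^{\nu(Q)}|Q|$. We are left with
\[
\eta^2\int_{Q_0}\sum_{k=0}^{k(x)}(-1)^kq_kf_kg_k\,dx .
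\]
Here $f_k(x),g_k(x)$ are the averages over the cube of generation $k$ in $\cS$ that contains $x$, $q_k(x)$ is the corresponding value of $q$, and $k(x)$ is the last such generation. We have $|q_k|\lesssim1$ and $|q_{k+1}-q_k|\lesssim\delta$. By \eqref{eq:pack} and orthogonality of martingale differences,
\[
\int\sum_{k\le k(x)}|f_k|^2\lesssim\eta^{-2},\qquad \int\sum_{k<k(x)}|f_{k+1}-f_k|^2\le1,
\]
and the same holds for $g$. Pair consecutive terms of the alternating sum, and bound a possible last term by $C\mathcal Mf\,\mathcal Mg$. The total is $\lesssim\eta^2(\delta\eta^{-2}+\eta^{-1}+1)$, which tends to zero.
\end{proof}

\subsection{Hankel structure of the commutators}
To turn these approximate identities into exact ones, fix a free ultrafilter $\omega$ and let $\cH$ be the ultrapower of $L^2(\R^d)$. A bounded sequence of operators acts on $\cH$, with norm equal to the $\omega$-limit of the norms. Sequences acting in the variable $x_i$ generate a von Neumann algebra $\mathfrak M_i$, and $\mathfrak M_1$ commutes with $\mathfrak M_2$.

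Take $\theta_n$ from Proposition \ref{prop:inner} in one of the variables. Let $M,D,\pi,\Delta$ be given by the sequences $M_{\theta_n},D_{\theta_n},\pi_{\theta_n},\pi_{\theta_n}^t$. Put $\lambda_T'=\pm\lambda_T$ according as $T^t=\pm T$. Then $M$ is a contraction and $D$ is normal. By Lemma \ref{lem:tame} and Proposition \ref{prop:inner},
\[
M=D+\pi+\Delta,\quad TD=DT,\quad T\pi=\lambda_T\pi,\quad \Delta T=\lambda_T'\Delta,\quad \Delta\,q(D,D^*)\,\pi=0 .
\]
Let $E_+$ and $E_-$ be the projections onto the smallest closed subspaces that reduce $D$ and contain $\pi\cH$ and $\Delta^*\cH$, respectively. They lie in the same algebra $\mathfrak M_i$ as $M$. They are mutually orthogonal, and $T$ acts on their ranges as $\lambda_T$ and $\lambda_T'$.

Put $E_0=1-E_+-E_-$. Since $\pi=E_+\pi$ and $\Delta=\Delta E_-$, the ranges of $E_+$ and $E_++E_0$ are invariant under $M$, and $E_0M^kE_0=D^kE_0$. So $M^k$ is block triangular, and its diagonal blocks commute with $T$. Therefore
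\begin{equation}\label{eq:blocks}
[T,M^k]=(\lambda_T-\lambda_T')E_+M^kE_-+E_+M^kE_0(\lambda_T-T)+(T-\lambda_T')E_0M^kE_- .
\end{equation}

Let $J_n$ be any cubes and $z=\lim_\omega\fint_{J_n}\theta_n$. Let $u\in\cH$ be given by $|J_n|^{-1/2}1_{J_n}$, tensored with a unit vector in the other variable. Normalized indicators are uniformly approximated by wavelet sums over $\rho(I,J_n)\le L$. Since $\|\theta_n\|_B\to0$, \eqref{eq:elem} gives $Du=zu$, $D^*u=\bar zu$ and $\Delta u=\pi^*u=0$. Hence $u=E_0u$, and
\begin{equation}\label{eq:mult}
M^ku=z^ku+E_+M^ku,\qquad \lim_\omega\fint_{J_n}\theta_n^k=z^k .
\end{equation}

The following is a standard consequence of the structure of triangular contractions, due to Sz.-Nagy and Foias.

\begin{lem}\label{lem:fact}
Let $M$ be a contraction and $E$ a projection in a von Neumann algebra, with $ME=EME$. Put $F=(1-E)M(1-E)$ and $Y_l=(1-E-F^*F)^{1/2}F^l$. There are $X_j$ in the algebra with
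\[
EM^k(1-E)=\sum_{j+l=k-1}X_jY_l,\qquad \sum_{j\ge0}X_jX_j^*\le1,\qquad \sum_{l\ge0}Y_l^*Y_l\le1 .
\]
\end{lem}

\begin{proof}
Let $A=ME$ and $G=EM(1-E)$, so that $EM^k(1-E)=\sum_{j+l=k-1}A^jGF^l$. As $M$ is a contraction, $G=(E-AA^*)^{1/2}U(1-E-F^*F)^{1/2}$ for a contraction $U$ \cite[Chapter IV]{FF}. Once compressed to the supports of the two square roots, $U$ is unique, and so belongs to the algebra. Take $X_j=A^j(E-AA^*)^{1/2}U$. Both estimates follow by telescoping.
\end{proof}

\subsection{Transference of the counterexample}

\begin{prop}\label{prop:fail}
If condition {\rm(3)} of Theorem \ref{thm:main} fails, there are $b\in C_c^1(\R^d)$ with $\cN(b)\lesssim1$ and $\|b\|_\pr$ arbitrarily large.
\end{prop}

\begin{proof}
By symmetry there are two cases.
\begin{enumerate}
\item[(I)] Both sets $\sigma(\cT_i)$ are non-empty. We take $\theta_n$ and $\theta_n'$ from Proposition \ref{prop:inner} for $\cT_1$ and $\cT_2$.
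\item[(II)] There is $\lambda\in\sigma_\R(\cT_1)$. We take $\theta_n$ for this $\lambda$, and $\theta_n'$ for the trivial system $\{0\}$ on $\R^{d_2}$.
\end{enumerate}
Primes on operators refer to the second variable. With $p$ from Theorem \ref{thm:MLZ}, put
\[
b_n(x)=p(\theta_n(x_1),\theta_n'(x_2)).
\]

Since $\int\theta_n=0$, \eqref{eq:mult} gives $\lim_\omega\fint_{Q_n}\theta_n^k=0$ for $k\ge1$. Also $|\theta_n|\to1$ in normalized measure on $Q_n$. So along $\omega$ the distribution of $\theta_n$ on $Q_n$ tends to the uniform distribution on $\mathbb T$, and likewise for $\theta_n'$. The averages of $b_n$ over $Q_n$ and over $Q_n'$ tend to zero uniformly. By \eqref{eq:CF},
\[
\lim_\omega\|b_n\|_\pr\gtrsim\lim_\omega\osc_4(b_n,Q_n\times Q_n')=\|p\|_4 .
\]
It remains to bound $\lim_\omega\|[T,[b_n,S]]\|$ for $T\in\cT_1$ and $S\in\cT_2$, independently of $p$.

\emph{Case} (I). This limit is the norm of $\sum\beta_{kk'}[T,M^k][S,M'^{k'}]$. Apply Lemma \ref{lem:fact} with $E=E_+$ and with $E=E_++E_0$. Each of the three terms in \eqref{eq:blocks} takes the form $\sum_{j+l=k-1}X_jY_l$, with a bounded row $(X_j)$ and a bounded column $(Y_l)$ in $\mathfrak M_1$. The same holds in $\mathfrak M_2$. As the algebras commute, we obtain nine terms of the form
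\[
\sum_{j,j',l,l'}X_jX_{j'}'\,\beta_{j+l+1,\,j'+l'+1}\,Y_lY_{l'}' .
\]
Each is the product of a bounded row, the matrix $\Gamma$ and a bounded column.

\emph{Case} (II). Let $B_k\in\mathfrak M_2$ be given by the sequence $C_S(\sum_{k'}\beta_{kk'}\theta_n'^{\,k'})$. We must bound $\sum_k[T,M^k]B_k$. Now $\lambda_T=\lambda_T'$, so the first term of \eqref{eq:blocks} is absent.

For the second term, apply Lemma \ref{lem:fact} to $M(E_++E_0)$ and $E_+$. Then $F=DE_0$ is normal, and $Y_l=y_l(F)(1-E_+)$ with $y_l(z)=(1-|z|^2)^{1/2}z^l$. Since $F$ commutes with $\mathfrak M_2$, the spectral theorem gives
\[
\Big\|\sum_kE_+M^kE_0B_k\Big\|^2\le\sup_{|z|\le1}\Big\|\sum_jG_j(z)^*G_j(z)\Big\|,\qquad G_j(z)=\sum_ly_l(z)B_{j+l+1}.
\]
Fix $z$. The operator $G_j(z)$ is given by the sequence $C_S(w_{j,n})$, where
\[
w_{j,n}=\sum_{l,k'}y_l(z)\beta_{j+l+1,k'}\theta_n'^{\,k'} .
\]
By \eqref{eq:krivine} it suffices to bound $\lim_\omega\|(w_{j,n})_j\|_{\BMO(\ell^2)}$. Take cubes $J_n$ that nearly attain the $L^2$ mean oscillation, and the corresponding unit vector $u$. By \eqref{eq:mult} and Lemma \ref{lem:fact} in the second variable,
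\begin{align*}
\lim_\omega\sum_j\fint_{J_n}\Big|w_{j,n}-\fint_{J_n}w_{j,n}\Big|^2
&=\sum_j\Big\|\sum_{j'}X_{j'}'\sum_{l,l'}\beta_{j+l+1,\,j'+l'+1}\,y_l(z)Y_{l'}'u\Big\|^2\\
&\le\|\Gamma\|^2\sum_l|y_l(z)|^2\sum_{l'}\|Y_{l'}'u\|^2\le1 .
\end{align*}
The third term of \eqref{eq:blocks} is handled by taking adjoints. This replaces $M$ by $M^*$, exchanges $E_+$ and $E_-$, and conjugates the symbols, so the same estimate applies.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Suppose (3) fails. By Proposition \ref{prop:fail} there are $b_k\in C_c^1$ with $\|b_k\|_\pr=1$ and $\cN(b_k)\le2^{-k}$. Their bi-commutators are compact on each $L^{p_1}L^{p_2}$. By interpolation with the product $\BMO$ upper bound, their norms there are $O(2^{-ck})$, with $c=c(p_1,p_2)>0$.

For $t\in\ell^1$, the series $b_t=\sum_kt_k\,k\,b_k$ converges in the norm $\sup_R\osc_2(\cdot,R)$, by \eqref{eq:rect}. Hence it converges in $L^2_{\rm loc}$ modulo functions of one variable. The bi-commutators of $b_t$ are norm limits of compact operators for all exponents.

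If every $b_t$ belonged to $\BMO_\pr$, then $t\mapsto b_t$ would be bounded from $\ell^1$ to $\BMO_\pr$ by the closed graph theorem. This contradicts $\|kb_k\|_\pr=k$. So some $b_t$ lies outside $\BMO_\pr$, and both (1) and (2) fail.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHLMO} E. Airta, T. Hyt\"onen, K. Li, H. Martikainen and T. Oikari, \emph{Off-diagonal estimates for bi-commutators}, arXiv:2005.03548.
\bibitem{BP} O. Blasco and S. Pott, \emph{Dyadic BMO on the bidisk}, Rev. Mat. Iberoamericana 21 (2005).
\bibitem{CLMP} C. Cabrelli, M. Lacey, U. Molter and J. Pipher, \emph{Variations on the theme of Journ\'e's lemma}, Houston J. Math. 32 (2006).
\bibitem{CF} S.-Y. A. Chang and R. Fefferman, \emph{Some recent developments in Fourier analysis and $H^p$-theory on product domains}, Bull. Amer. Math. Soc. 12 (1985).
\bibitem{CRW} R. Coifman, R. Rochberg and G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976).
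\bibitem{DO} L. Dalenc and Y. Ou, \emph{Upper bound for multi-parameter iterated commutators}, arXiv:1401.5994.
\bibitem{DP} L. Dalenc and S. Petermichl, \emph{A lower bound criterion for iterated commutators}, arXiv:1307.6423.
\bibitem{DPV} K. Domelevo, S. Petermichl and A. Volberg, \emph{Strips and iterated commutators, a counterexample to the characterization of symbols of repeated commutators of dyadic shift by Chang--Fefferman class}, arXiv:2612.39583.
\bibitem{FL} S. Ferguson and M. Lacey, \emph{A characterization of product BMO by commutators}, Acta Math. 189 (2002).
\bibitem{FF} C. Foias and A. Frazho, \emph{The commutant lifting approach to interpolation problems}, Birkh\"auser, 1990.
\bibitem{FJ} M. Frazier and B. Jawerth, \emph{A discrete transform and decompositions of distribution spaces}, J. Funct. Anal. 93 (1990).
\bibitem{HTV} I. Holmes, S. Treil and A. Volberg, \emph{Dyadic bi-parameter repeated commutator and dyadic product BMO}, arXiv:2101.00763.
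\bibitem{H} T. Hyt\"onen, \emph{The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator}, J. Math. Pures Appl. 156 (2021).
\bibitem{J} J.-L. Journ\'e, \emph{A covering lemma for product spaces}, Proc. Amer. Math. Soc. 96 (1986).
\bibitem{LPPW} M. Lacey, S. Petermichl, J. Pipher and B. Wick, \emph{Multiparameter Riesz commutators}, Amer. J. Math. 131 (2009).
\bibitem{LPR} A. Limani, K.-M. Perfekt and E. Rydhe, \emph{Carleson embeddings, weak factorisation and Hankel forms in the bidisc}, arXiv:2612.24626.
\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces II}, Springer, 1979.
\bibitem{MLZ} T. Ma, Y. Lu and C. Zu, \emph{Nehari's problem on the polydisc and the Schatten class threshold for Helson forms}, arXiv:2612.27073.
\bibitem{MO} H. Martikainen and T. Oikari, \emph{On the compactness of the bi-commutator}, arXiv:2405.05460.
\bibitem{MC} Y. Meyer and R. Coifman, \emph{Wavelets: Calder\'on--Zygmund and multilinear operators}, Cambridge University Press, 1997.
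\bibitem{MPTT} C. Muscalu, J. Pipher, T. Tao and C. Thiele, \emph{Bi-parameter paraproducts}, Acta Math. 193 (2004).
\bibitem{U78} A. Uchiyama, \emph{On the compactness of operators of Hankel type}, T\^ohoku Math. J. 30 (1978).
\bibitem{U82} A. Uchiyama, \emph{A constructive proof of the Fefferman--Stein decomposition of $\BMO(\R^n)$}, Acta Math. 148 (1982).
\end{thebibliography}

\end{document}
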